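\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}

\title{Sharp Gevrey regularity and loss of analyticity for Euler patches touching the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\pagestyle{plain}

\begin{abstract}
A $C^{1,\gamma}$ Euler vortex patch in the half plane is known to keep its regularity even if it touches the boundary. We determine how much higher regularity survives such a contact. We prove that the classes $C^{k,\gamma}$, and the Gevrey classes $G^s$ with $s\ge 2$, are preserved for all time. The index $2$ is sharp. A disk tangent to the boundary loses analyticity instantly, and at all times outside a set of zero capacity it belongs to no class $G^s$ with $s<2$.
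\end{abstract}

\section{Introduction}

We identify $\mathbb R^2$ with $\C$ and consider an ideal incompressible fluid in the half plane $D=\{\im\zeta>0\}$, with velocity $u=u_1+iu_2$ tangent to $\partial D$. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ solves
\begin{equation}\label{euler}
\partial_t\omega+(u\cdot\nabla)\omega=0,
\end{equation}
and the velocity is recovered from it by the Biot--Savart law
\begin{equation}\label{BS}
\overline{u(\zeta)}=\frac1{2\pi i}\int_D\Big(\frac1{\zeta-\eta}-\frac1{\zeta-\bar\eta}\Big)\omega(\eta)\,dA(\eta).
\end{equation}
Bounded and integrable initial vorticity gives rise to a unique global solution, which is transported by the flow map $\Phi_t$ of $u$ \cite{Y,MB}. In particular, if $\omega_0=\chi_{\Omega(0)}$, then $\omega(t)=\chi_{\Omega(t)}$ with $\Omega(t)=\Phi_t(\Omega(0))$. Such a solution is called a vortex patch. We measure its regularity as follows.

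\begin{definition}
Let $\T=\mathbb R/2\pi\mathbb Z$. For a $C^1$ curve $z:\T\to\C$, set
\[
[z]=\inf_{\alpha\ne\beta}\frac{|z(\alpha)-z(\beta)|}{|\alpha-\beta|},
\]
where $|\alpha-\beta|$ is the distance in $\T$. We call $z$ admissible if $[z]>0$, the curve is oriented counterclockwise, and $\im z\ge0$. A function $f$ is in the Gevrey class $G^s$, $s\ge1$, if $\|f^{(n)}\|_{L^\infty}\le C^{n+1}(n!)^s$ for some $C$ and all $n\ge 0$.
\end{definition}

Thus $G^1$ is the class of real analytic functions. An admissible curve may touch $\partial D$ on any closed set. If $z_0$ parametrizes $\partial\Omega(0)$, we write
\[
z(t,\alpha)=\Phi_t(z_0(\alpha)).
\]

In the whole plane, Chemin \cite{Ch} proved that the smoothness of a patch boundary persists for all time; see also Bertozzi and Constantin \cite{BC}. Patches that touch a wall are harder to treat, because such a patch meets its own mirror image. Depauw \cite{De} obtained local in time $C^{1,\gamma}$ regularity in this situation, and Dutrifoy \cite{Du} obtained global regularity with a smaller H\"older exponent. Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} proved global $C^{1,\gamma}$ regularity in the half plane with no loss. As far as we know, it has not been determined which stronger regularity classes are preserved by an Euler patch in contact with the wall.

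For smooth solutions the wall causes no loss at all. Analyticity up to the boundary persists by a theorem of Bardos and Benachour \cite{BB}, and so does every Gevrey class, as shown by Kukavica and Vicol \cite{KV}. One might expect the same for patches. We show that this is false, and we find the exact threshold.

We prove three theorems.

\begin{thm}\label{smooth}
Let $k\ge1$, $\gamma\in(0,1)$, and let $z_0\in C^{k,\gamma}$ be admissible. Then $z(t,\cdot)\in C^{k,\gamma}$ for all $t\ge0$, and $t\mapsto z(t,\cdot)$ is real analytic with values in $C^{k,\gamma}$.
\end{thm}

\begin{thm}\label{gevrey}
Let $s\ge2$, and let $z_0\in G^s$ be admissible. Then $z(t,\cdot)\in G^s$ for all $t\ge0$. If $z_0$ does not touch $\partial D$, the same is true for every $s\ge1$.
\end{thm}

The restriction $s\ge2$ cannot be removed, even for the simplest touching patch.

\begin{thm}\label{loss}
Let $\Omega(0)=\{|\zeta-i|<1\}$. For each $t\geq 0$, the curve $\partial\Omega(t)$ touches $\partial D$ at exactly one point. There is a set $\mathcal E\subset[0,\infty)$ of zero logarithmic capacity with the following property. If $t\notin\mathcal E$, then in no neighborhood of the contact point is $\partial\Omega(t)$ the graph of a function of class $G^s$ with $s<2$. In particular, it is not analytic.
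\end{thm}

\textbf{Remarks}. 1. A set of zero capacity has Hausdorff dimension zero. At all other times, the Gevrey index of the patch in Theorem \ref{loss} is exactly $2$. We do not know whether $\mathcal E$ has to contain any positive time.

2. After odd reflection, Theorem \ref{loss} describes two tangent disks of opposite vorticity in the whole plane.

3. The loss is caused by repeated reflection in the wall and in the patch boundary. The $n$-th time derivative of the solution at $t=0$ has a complex singularity at distance $1/(n+1)$ from the contact point. Such chains of images are classical for tangent circles, and were used in the theory of composite media by Bonnetier and Vogelius \cite{BV}.

4. Treating contour dynamics as an ODE in a Banach space is standard in the plane \cite{MB}. Time analyticity of Lagrangian trajectories goes back to Serfati \cite{Se}; see \cite{BM} for patches in the plane. We also use the Schwarz function of the patch boundary, a classical tool \cite{Da,Sa}. The case without contact in Theorem \ref{gevrey} is included only for comparison.

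\medskip

The paper is arranged as follows. In section 2, we write the contour equation as a holomorphic ODE in a space adapted to the contact, and prove Theorem \ref{smooth}. In section 3, we estimate how much analyticity one Picard iteration can lose, and prove Theorem \ref{gevrey}. Section 4 is devoted to the tangent disk and to Theorem \ref{loss}. Two estimates of a standard nature are proved in the appendix. We write $\|\cdot\|_{k,\gamma}$ for the norm in $C^{k,\gamma}(\T)$. The letters $C$ and $c$ stand for positive constants whose values may differ between formulas.

\section{Smooth patches}

For a curve $a$ with $[a]>0$, let $\Ext a$ be the closure of the unbounded component of $\C\setminus a(\T)$. For a function $b$ on $\T$, define
\[
\Ca[a,b](\zeta)=\frac1{2\pi i}\int_\T\frac{b(\beta)a'(\beta)}{\zeta-a(\beta)}\,d\beta
\]
in that component, and extend it to $\Ext a$ by continuity. The following estimates are proved in the appendix.

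\begin{prop}\label{cauchy}
Let $k\ge1$, let $a,b,e\in C^{k,\gamma}$, and suppose that $[a]>0$ and $e(\T)\subset\Ext a$. Set $f=\Ca[a,b]$ and $M_j=\|a\|_{j,\gamma}+\|b\|_{j,\gamma}+\|e\|_{j,\gamma}$. Then $f$ is Lipschitz on $\Ext a$, the functions $f,\dots,f^{(k)}$ are in $C^\gamma(\Ext a)$, and $f\circ e\in C^{k,\gamma}$. The corresponding norms are bounded in terms of $k$, $\gamma$, $[a]$ and $M_k$. If $k\ge2$, then
\begin{equation}\label{tame}
\|f\circ e\|_{k,\gamma}\le C(k,\gamma,[a],M_{k-1})(1+M_k).
\end{equation}
\end{prop}

Let $z$ be an admissible parametrization of $\partial\Omega$, and let $w=\bar z$. For a function $f$ of a complex variable we write $f^*(\zeta)=\overline{f(\bar\zeta)}$. By Green's formula,
\[
g(\zeta):=\Ca[z,w](\zeta)=\frac1\pi\int_\Omega\frac{dA(\eta)}{\zeta-\eta},\qquad \zeta\in\Ext z,
\]
and $\Ca[w,z]=-g^*$. Hence \eqref{BS} says that $\bar u=U$ on $\overline D\setminus\Omega$, where
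\begin{equation}\label{U}
U=\frac1{2i}\big(\Ca[z,w]+\Ca[w,z]\big)=\frac1{2i}(g-g^*).
\end{equation}
Since $U^*=U$, the boundary of the patch moves according to
\begin{equation}\label{ODE}
\partial_t(z,w)=F(z,w):=(U\circ w,\;U\circ z).
\end{equation}
We now regard $z$ and $w$ as independent complex valued unknowns, with $U$ given by the first expression in \eqref{U}. The two curves must not cross, and this is ensured by the choice of the space. Fix an admissible $z_0\in C^{k,\gamma}$ and put $h=\im z_0$. Let $X$ be the Banach space of pairs $(p,q)$ of $C^{k,\gamma}$ functions such that $|p-q|\le Ch$ for some $C$, with the norm
\[
\|(p,q)\|_X=\|p\|_{k,\gamma}+\|q\|_{k,\gamma}+\sup_{h>0}\frac{|p-q|}{h}.
\]

\begin{prop}\label{holo}
Suppose that $\|z_0\|_{k,\gamma}\le M$ and $[z_0]\ge1/M$. There are $r,C>0$, depending only on $k,\gamma,M$, such that $F$ maps the ball of radius $r$ about $(z_0,\bar z_0)$ in $X$ holomorphically into the ball of radius $C$ about the origin.
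\end{prop}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{smooth}]
By Proposition \ref{holo} and the Cauchy estimates, $F$ is Lipschitz on the ball of radius $r/2$. Hence there is $\tau=\tau(k,\gamma,M)>0$ such that the Picard iterates $(z^j,w^j)$ for \eqref{ODE} stay in this ball for complex $|t|\le\tau$, and converge to a solution which is holomorphic in $t$, with
\begin{equation}\label{picard}
\|(z^j,w^j)(t)-(z,w)(t)\|_X\le C2^{-j}.
\end{equation}
The map $F$ commutes with $(z,w)\mapsto(\bar w,\bar z)$. So for real $t$ we have $w^j=\overline{z^j}$ and $w=\bar z$. Taking $r$ small, we see that for real $t$ all these curves are admissible, and
\begin{equation}\label{height}
[z^j]\ge\tfrac12[z_0],\qquad \tfrac12h\le\im z^j\le2h,
\end{equation}
with the same bounds for $z$. The curve $z$ moves with the velocity generated by the region it encloses. By uniqueness, this region is the patch $\Omega(t)$, and $z(t,\cdot)=\Phi_t\circ z_0$.

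It remains to bound $\|z\|_{k,\gamma}$ and $1/[z]$ on finite time intervals, since we can then repeat the construction from any time. We use the following result of \cite{KRYZ}: for a $C^{1,\gamma}$ patch in $D$, possibly touching $\partial D$, both $\|\nabla u\|_{L^\infty}$ and the $C^{1,\gamma}$ norm of the constant speed parametrization of $\partial\Omega(t)$ are bounded on finite time intervals. The first bound shows that $\Phi_t$ is bi-Lipschitz, which controls $1/[z]$ and $\|\partial_\alpha z\|_{L^\infty}$. Proposition \ref{cauchy}, applied to the constant speed parametrization, then bounds $U'$ in $C^\gamma(\Ext z\cap\Ext w)$. The equation $\partial_t\partial_\alpha z=U'(w)\,\partial_\alpha w$ and Gronwall's inequality give a bound on $\|z\|_{1,\gamma}$. For $2\le j\le k$, estimate \eqref{tame} gives
\[
\|\partial_tz\|_{j,\gamma}\le C\big([z],\|z\|_{j-1,\gamma}\big)\big(1+\|z\|_{j,\gamma}\big),
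\]
and we conclude by induction on $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holo}]
Since $\im z_0\ge0$, we have
\[
|z_0(\alpha)-\overline{z_0(\beta)}|\ge\max\{|z_0(\alpha)-z_0(\beta)|,\,h(\alpha)\}.
\]
If $\|(p,q)\|_X<r$, then $|p(\alpha)-q(\beta)|\le r(h(\alpha)+|\alpha-\beta|)$. So for small $r$ every $(z,w)$ in the ball satisfies $[z],[w]\ge1/(2M)$ and
\begin{equation}\label{sep}
|z(\alpha)-w(\beta)|\ge c\big(|\alpha-\beta|+h(\alpha)\big),
\end{equation}
and the same holds with $z$ and $w$ interchanged.

If $h(\alpha)=0$, then $z(\alpha)=w(\alpha)$. If $h(\alpha)>0$, then by \eqref{sep} the winding number of $w$ about $z(\alpha)$ is constant on the ball, and it is zero at the center. In both cases $z(\alpha)\in\Ext w$. Likewise $w(\alpha)\in\Ext z$. Proposition \ref{cauchy} therefore bounds both components of $F$ in $C^{k,\gamma}$. It also shows that
\[
|U(w(\alpha))-U(z(\alpha))|\le C|w(\alpha)-z(\alpha)|\le Ch(\alpha).
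\]
Thus $F$ is bounded as a map into $X$.

Since $\Ca[a,1]=0$, for $a,b,e\in\{z,w\}$ we have
\[
\Ca[a,b](e(\alpha))=\frac1{2\pi i}\int_\T\frac{(b(\beta)-b(\alpha))\,a'(\beta)}{e(\alpha)-a(\beta)}\,d\beta .
\]
The integrand is uniformly bounded by \eqref{sep}, and it is holomorphic in $(z,w)$. So $F(z,w)(\alpha)$ is holomorphic for each $\alpha$. By Cauchy's formula, the Taylor coefficients along any complex line satisfy the Cauchy estimates in the norm of $X$. Hence $F$ is holomorphic with values in $X$.
\end{proof}

\section{Gevrey patches}

Fix $\gamma\in(0,1)$. For a $2\pi$-periodic function $f$ which is holomorphic in the strip $|\im\alpha|<\delta$, set
\[
\|f\|_\delta=\sup_{|y|<\delta}\|f(\cdot+iy)\|_{2,\gamma}.
\]
The next proposition is the source of the index $2$. It says that the vector field $F$ narrows a strip of width $\delta$ by at most $C\delta^2$. One can therefore afford about $1/\delta$ Picard iterations.

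\begin{prop}\label{strip}
For each $M$ there are $C_1,\delta_1>0$ with the following property. Let $0<\delta\le\delta_1$, let $z$ be admissible with $[z]\ge1/M$ and $\|z\|_\delta\le M$, and let $w=z^*$. Then $U\circ w$ extends holomorphically, with
\[
\|U\circ w\|_{\delta-C_1\delta^2}\le C_1 .
\]
If $\min_\T\im z>C_1\delta$, then $\|U\circ w\|_\delta\le C_1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{gevrey}]
Recall that a periodic function $f$ is in $G^s$ if and only if its Fourier coefficients satisfy $|\hat f(m)|\le Ce^{-c|m|^{1/s}}$ for some $C,c>0$. We will prove that $z(t,\cdot)\in G^s$ on an interval $[0,\tau]$, where $\tau$ depends only on $[z_0]$ and $\|z_0\|_{4,\gamma}$. By Theorem \ref{smooth}, the argument can then be repeated to reach any time.

For a large integer $n$, let
\[
\epsilon_n=\sum_{|m|>n^s}|\hat z_0(m)|\le Ce^{-cn},\qquad
Z_0(\alpha)=i\epsilon_n+\sum_{|m|\le n^s}\hat z_0(m)e^{im\alpha}.
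\]
Then $\im Z_0\ge\im z_0$ and $\|Z_0-z_0\|_{L^\infty}\le2\epsilon_n$. For large $n$ the curve $Z_0$ is admissible, with $[Z_0]\ge[z_0]/2$.

Put $\delta=\eta n^{1-s}$, where $\eta>0$ is small and independent of $n$. For $|m|\le n^s$ we have $\delta|m|\le\eta|m|^{1/s}$, so
\[
\|Z_0\|_\delta\le\epsilon_n+C\sum_m(1+|m|)^3|\hat z_0(m)|e^{\eta|m|^{1/s}}.
\]
As $\eta\to0$, the last sum tends to a number bounded by $C\|z_0\|_{4,\gamma}$. Hence we can choose $M$, depending only on $[z_0]$ and $\|z_0\|_{4,\gamma}$, such that $[Z_0]\ge2/M$ and $\|Z_0\|_\delta\le M/2$ for all small $\eta$ and large $n$. Let $C_1,\delta_1$ be given by Proposition \ref{strip}. We also require $\eta\le\min\{\delta_1,1/(2C_1)\}$.

Let $Z$ be the solution with initial curve $Z_0$, and let $Z^j$ be its Picard iterates. Choose $\tau=\tau(M)$ so that \eqref{picard} and \eqref{height} hold with $k=2$, and so that $C_1\tau\le M/2$. By Proposition \ref{strip} and induction,
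\[
\|Z^j(t)\|_{\delta-jC_1\delta^2}\le M\qquad\text{for }0\le t\le\tau,\quad j\le\frac1{2C_1\delta}.
\]
If $s\ge2$, then $1/(2C_1\delta)\ge n^{s-1}\ge n$, and we obtain
\begin{equation}\label{iterate}
\|Z^n(t)\|_{\delta/2}\le M .
\end{equation}
If $z_0$ does not touch $\partial D$, take $\eta$ so small that $2C_1\eta<\min\im z_0$. By \eqref{height}, the second statement of Proposition \ref{strip} applies to all iterates. So in this case \eqref{iterate} holds for every $s\ge1$.

Next we compare $z$ and $Z$. Let $\epsilon(t)=\|z(t)-Z(t)\|_{L^\infty}$. Outside the $\epsilon$-neighborhood of $\partial\Omega(t)$, the two curves have the same winding number. So the symmetric difference of the two patches lies in this neighborhood. By \eqref{BS}, their velocities differ by at most $C\epsilon\log(2+1/\epsilon)$. Since $u$ is Lipschitz, $\epsilon'\le C\epsilon\log(2+1/\epsilon)$. Therefore $\epsilon(t)\le Ce^{-cn}$ on $[0,\tau]$, with a smaller $c>0$.

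Combining this with \eqref{picard} and \eqref{iterate}, we find
\[
|\hat z(t,m)|\le Ce^{-cn}+C2^{-n}+Me^{-\eta n^{1-s}|m|/2}.
\]
The choice $n=\lceil|m|^{1/s}\rceil$ shows that $z(t,\cdot)\in G^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strip}]
All constants depend only on $M$ and $\gamma$. Let $\Gamma_y=z(\T+iy)$, and let $\Omega$ be the region enclosed by $\Gamma_0$. For real $\alpha$,
\begin{equation}\label{taylor}
z(\alpha+iy)=z(\alpha)+iyz'(\alpha)+O(y^2),
\end{equation}
and $iz'(\alpha)$ is an inner normal to $\Gamma_0$. If $\delta_1$ is small, then the curves $\Gamma_y$, $|y|<\delta$, are disjoint and move inward as $y$ increases. They satisfy $[z(\cdot+iy)]\ge1/(2M)$, and
\begin{equation}\label{depth}
\dist(z(\alpha+iy),\Gamma_0)\ge|y||z'(\alpha)|-C\delta^2 .
\end{equation}

Fix $0<y<\delta$, and let $V_y$ be the open exterior of $\Gamma_y$. By Cauchy's theorem, the function $\Ca[z(\cdot+iy),w(\cdot+iy)]$ is a continuation of $g$ to $V_y$. We have
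\[
U\circ w=\frac1{2i}\big(g\circ w-(g\circ z)^*\big).
\]
By Proposition \ref{cauchy}, it is enough to check that $z(\alpha+iy')$ and $w(\alpha+iy')$ lie in $V_y$ when $|y'|<y-C_1\delta^2$, and then to let $y\to\delta$.

For $z(\alpha+iy')$ this holds whenever $|y'|<y$. Suppose that $|y'|<y$ and that $\zeta=w(\alpha+iy')$ is not in $V_y$. Then $\zeta\in\Omega$. Let $\rho=\dist(\zeta,\Gamma_0)$. The disk of radius $\rho$ about $\zeta$ lies in $D$, so by \eqref{taylor},
\begin{equation}\label{upper}
\rho+\im z(\alpha)\le\im\zeta+\im z(\alpha)\le|\zeta-\overline{z(\alpha)}|\le|y'||z'(\alpha)|+C\delta^2 .
\end{equation}
This is impossible if $\min\im z>C_1\delta$ and $C_1$ is large, which proves the second statement.

In general, a shortest segment from $\zeta$ to $\Gamma_0$ meets $\Gamma_y$ at some point $z(\beta+iy)$. By \eqref{upper},
\[
M^{-1}|\alpha-\beta|\le|z(\beta)-\overline{z(\alpha)}|\le C\delta .
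\]
Hence \eqref{depth} gives
\[
\rho\ge y|z'(\beta)|-C\delta^2\ge y|z'(\alpha)|-C\delta^2 .
\]
Comparing with \eqref{upper} and using $|z'|\ge1/M$, we get $|y'|\ge y-C\delta^2$, as required.
\end{proof}

\section{Example with loss of analyticity}

In this section $z_0(\alpha)=i-ie^{i\alpha}$, so that $h=1-\cos\alpha$. We write $\Gamma_0=\partial\Omega(0)$. By Theorem \ref{smooth}, the functions $z$ and $w=\bar z$ extend holomorphically in $t$, with values in $C^{2,\gamma}$, to a neighborhood of $[0,\infty)$. By \eqref{height}, $\im z(t,\alpha)$ is comparable to $h(\alpha)$, locally uniformly in $t\ge0$. So there is exactly one contact point. Set
\[
x(t)=z(t,0),\qquad\mu(t)=\partial_\alpha z(t,0).
\]
For $t\ge0$ the number $x(t)$ is real and $\mu(t)$ is positive. We will detect the singularity by means of the integral
\begin{equation}\label{E}
E(t,\lambda)=\frac1{2\pi i}\int_\T w\,\exp\Big(i\lambda\frac{z-x(t)}{\mu(t)}\Big)\partial_\alpha z\,d\alpha,\qquad\lambda\ge1 .
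\end{equation}
For a power series $f$ in $t$, we denote its $n$-th coefficient by $[t^n]f$.

\begin{prop}\label{coefficient}
Let $\lambda_N=100N^2\log N$. For all large $N$,
\[
\big|[t^N]E(t,\lambda_N)\big|\ge e^{-102N\log N}.
\]
\end{prop}

The following lemma is proved in the appendix.

\begin{lemma}\label{decay}
Let $t\ge0$ and $s>1$. If $\partial\Omega(t)$ is the graph of a $G^s$ function near the contact point, then $|E(t,\lambda)|\le Ce^{-c\lambda^{1/s}}$ for some $C,c>0$.
\end{lemma}

Let us show how these two statements imply the theorem.

\begin{proof}[Proof of Theorem \ref{loss}]
Fix $T>0$. For $|\alpha|\le\pi$, the function
\[
\Theta(t,\alpha)=\frac{z(t,\alpha)-x(t)}{\mu(t)}-\alpha
\]
vanishes at $\alpha=0$ together with $\partial_\alpha\Theta$. It depends continuously on the complex variable $t$ in the $C^2$ norm. For $t\in[0,T]$ we have $\im\Theta\ge c\alpha^2$. Therefore $\im\Theta\ge0$ for all $t$ in a connected complex neighborhood $\mathcal O$ of $[0,T]$. After shrinking $\mathcal O$, we get $|E(t,\lambda)|\le C$ for all $t\in\mathcal O$ and $\lambda\ge1$.

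The functions
\[
v_N(t)=\frac{\log|E(t,\lambda_N)|}{N\log N}
\]
are subharmonic and uniformly bounded above in $\mathcal O$. For such a sequence, either $v_N\to-\infty$ locally uniformly, or $\limsup v_N>-\infty$ outside a set of zero capacity \cite[Theorems 3.4.3 and 3.5.1]{Ra}. The first alternative is excluded. Indeed, if the disk $|t|\le\tau_0$ lies in $\mathcal O$, then Proposition \ref{coefficient} and the Cauchy estimates give
\[
\sup_{|t|\le\tau_0}|E(t,\lambda_N)|\ge\tau_0^Ne^{-102N\log N}.
\]

Now suppose that $\partial\Omega(t)$ is of class $G^s$ near the contact point, for some $t\in[0,T]$ and $s<2$. We may assume that $s>1$. By Lemma \ref{decay},
\[
v_N(t)\le \frac{C-cN^{2/s}}{N\log N}\to-\infty .
\]
So all such times lie in a set of zero capacity. It remains to take the union over $T=1,2,\dots$.
\end{proof}

The rest of the section is devoted to Proposition \ref{coefficient}. For $f$ holomorphic near $\Gamma_0$, let
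\[
\Pi f(\zeta)=\frac1{2\pi i}\oint_{\Gamma_0}\frac{f(\eta)}{\zeta-\eta}\,d\eta,\qquad\zeta\notin\overline{\Omega(0)}.
\]
Moving the contour inward, we see that $\Pi f$ extends holomorphically across $\Gamma_0$. If $f$ is rational, then $\Pi f$ is the sum of its principal parts at the poles in $\Omega(0)$. On $\Gamma_0$ we have
\[
\bar\zeta=S_0(\zeta):=-i+\frac1{\zeta-i}=\frac\zeta{1+i\zeta}.
\]
The Schwarz function of $\partial\Omega(t)$ is not available for $t>0$, but it does exist as a formal power series.

\begin{lemma}\label{formal}
There is a formal series $S=\sum_{m\ge0}t^mS_m(\zeta)$, with coefficients holomorphic near $\Gamma_0$, such that
\begin{equation}\label{Seq}
\partial_tS=U(t,\zeta)-U(t,S)\,\partial_\zeta S,\qquad U=\sum_{m\ge0}t^mU_m,\quad U_m=\frac{\Pi S_m-(\Pi S_m)^*}{2i}.
\end{equation}
The Taylor series of $E(t,\lambda)$ at $t=0$ is
\begin{equation}\label{Eformal}
\frac1{2\pi i}\oint_{\Gamma_0}S(t,\zeta)\exp\Big(i\lambda\frac{\zeta-x(t)}{\mu(t)}\Big)d\zeta .
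\end{equation}
\end{lemma}

\begin{proof}
Let $(\mathsf z^n,\mathsf w^n)$ be the Taylor polynomial of $(z,w)$ of degree $n$ at $t=0$. Its coefficients belong to $X$. Suppose that they are real analytic in $\alpha$; this is true for $n=0$. Then
\[
\mathsf S^n(t,\cdot)=\mathsf w^n(t,\cdot)\circ\mathsf z^n(t,\cdot)^{-1}
\]
is holomorphic in $(t,\zeta)$ near $\{0\}\times\Gamma_0$. For small real $t$, Cauchy's theorem gives
\[
\Ca[\mathsf z^n,\mathsf w^n]=\Pi\mathsf S^n,\qquad \Ca[\mathsf w^n,\mathsf z^n]=-(\Pi\mathsf S^n)^* .
\]
These two functions are analytic in $t$, and holomorphic in a fixed neighborhood of $\Ext z_0\cap\Ext\bar z_0$. That set contains both initial curves. Hence $F(\mathsf z^n,\mathsf w^n)$ is jointly analytic in $(t,\alpha)$. It differs from $F(z,w)$ by $O(t^{n+1})$. By \eqref{ODE}, the Taylor coefficients of order $n+1$ are analytic in $\alpha$ as well.

By induction, $\mathsf S^n$ is defined for all $n$, and $S_m=[t^m]\mathsf S^n$ does not depend on $n\ge m$. The identity $w=S(t,z)$ holds for formal series. Differentiating it in $t$ and using \eqref{ODE}, we obtain \eqref{Seq}. To get \eqref{Eformal}, replace $(z,w)$ by $(\mathsf z^n,\mathsf w^n)$ in \eqref{E}, which causes an error $O(t^{n+1})$, and deform the contour to $\Gamma_0$.
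\end{proof}

It is convenient to use the coordinate $\xi=i/\zeta$. In this coordinate $\Omega(0)=\{\operatorname{Re}\xi>1/2\}$, the contact point is $\xi=\infty$, and $S_0$ is the translation $\xi\mapsto\xi-1$. For $k\in\mathbb Z$, let
\[
p_k=i/k,\qquad B_k(r)=\{\zeta:|\xi-k|<r\},
\]
with $p_0=\infty$. Then $S_0(p_k)=p_{k-1}$ and $S_0(B_k(r))=B_{k-1}(r)$. Complex conjugation maps $B_k(r)$ to $B_{-k}(r)$.

\begin{lemma}\label{poles}
Each $S_m$ is rational, and its poles lie among the points $p_k$ with $|k|\le m+1$. The pole at $p_{m+1}$ is simple, with residue $(i/2)^m/m!$.
\end{lemma}

\begin{proof}
This is true for $m=0$. Assume it up to order $m$. Then for $j\le m$, the poles of $U_j$ lie among the $p_k$ with $|k|\le j+1$. By \eqref{Seq}, the function $(m+1)S_{m+1}-U_m$ is a linear combination of products
\begin{equation}\label{products}
U_j^{(l)}(S_0)\,S_{m_1}\cdots S_{m_l}\,S_{m_0}',\qquad j+m_0+\dots+m_l=m,\quad m_1,\dots,m_l\ge1 .
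\end{equation}
These are rational, and their poles lie among the $p_k$ with $|k|\le m+2$. The only term of $(m+1)S_{m+1}$ that is singular at $p_{m+2}$ is $-U_m(S_0)S_0'$. Its pole is simple. Its residue equals that of $-U_m$ at $p_{m+1}$, which is $i/2$ times the residue of $S_m$ at $p_{m+1}$.
\end{proof}

We have to show that this last pole is not masked by the others. From now on $N$ is a large integer, and all constants are independent of $N$. We begin with a rough bound.

\begin{lemma}\label{rough}
Outside the disks $B_k(1/4)$, $|k|\le N+2$, we have
\[
|S_m|\le N^{7m}\quad(1\le m\le N),\qquad|U_m|\le N^{7(m+1)}\quad(0\le m\le N).
\]
\end{lemma}

\begin{proof}
For $0\le m\le N+1$, put
\[
r_m=\frac18\Big(1+\frac m{N+1}\Big),\qquad K_m=\C\setminus\bigcup_{|k|\le m+1}B_k(r_m).
\]
These are decreasing compact sets, invariant under conjugation, and $|S_0|+|S_0'|\le C$ on $K_0$. Both $K_{m+1}$ and $S_0(K_{m+1})$ avoid the disks $B_k(r_{m+1})$ with $|k|\le m+1$. Since $|d\zeta|=|\xi|^{-2}|d\xi|$, both are at distance at least $\epsilon=cN^{-3}$ from $\C\setminus K_m$.

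Define $S^0=S_0$ and
\[
S^{m+1}=S_0+\int_0^t\big(U^m(t',\zeta)-U^m(t',S^m)\,\partial_\zeta S^m\big)\,dt',
\]
where $U^m$ is obtained from $S^m$, coefficient by coefficient, as in \eqref{Seq}. We claim that for $|t|\le\tau_N=c'\epsilon^2$, with $c'$ small, $S^m$ is holomorphic near $K_m$ and satisfies $|S^m-S_0|\le\epsilon/2$ there.

Assume this for some $m\le N$. Then $\Pi S^m$ can be written as an integral over the circles $\partial B_k(r_m)$, $1\le k\le m+1$, whose total length is bounded. So $|U^m|\le C/\epsilon$ at distance at least $\epsilon/2$ from $\C\setminus K_m$. This applies to the points $\zeta$ and $S^m(t,\zeta)$ with $\zeta\in K_{m+1}$. The Cauchy estimates also give $|\partial_\zeta S^m|\le C$ on $K_{m+1}$. Hence $|S^{m+1}-S_0|\le C\tau_N/\epsilon\le\epsilon/2$ on $K_{m+1}$, which proves the claim.

By induction, $S^m$ and $U^m$ agree with $S$ and $U$ through order $t^m$. The Cauchy estimates in $t$ now give $|S_m|\le\tau_N^{-m}$ for $m\ge1$, and $|U_m|\le C\epsilon^{-1}\tau_N^{-m}$, on $K_{N+1}$.
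\end{proof}

Next we measure the size of each pole. For $0\le m\le N$ and $1\le k\le m+1$, let
\[
\rho_m=\frac13+\frac m{12N},\qquad
\sigma_{m,k}=\sup_\phi\big|\Res_{p_k}(S_m\phi)\big|,
\]
where $\phi$ ranges over holomorphic functions in $B_k(\rho_m)$ with $|\phi|\le1$.

\begin{lemma}\label{fine}
For $0\le m\le N$ and $1\le k\le m+1$,
\[
\sigma_{m,k}\le3\,\frac{2^{-m}}{m!}\,N^{27(m+1-k)}.
\]
\end{lemma}

\begin{proof}
Put $\nu_{m,k}=2^mm!\,\sigma_{m,k}$, and call $m+1-k$ the defect of the pair $(m,k)$. We prove by induction on $m$ that
\begin{equation}\label{claim}
\nu_{m,k}\le(1+1/N)^mN^{27(m+1-k)}.
\end{equation}
If the defect is zero, then $\nu_{m,k}=1$ by Lemma \ref{poles}. So consider a pair $(m+1,k)$ with $m<N$ and with defect $d=m+2-k\ge1$.

\textbf{Case 1}: $k\le d+2$. Then $m+1\le3d$. Integrating over $\partial B_k(1/4)$ and using Lemma \ref{rough}, we get
\[
\nu_{m+1,k}\le C(2N)^{m+1}N^{7(m+1)}\le N^{27d}.
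\]

\textbf{Case 2}: $k>d+2$. A factor in \eqref{products} can be singular at $p_k$ only if its order in $t$ is at least $k-2$. The remaining factors then have total order at most $d<k-2$, so they are regular at $p_k$. Thus the singular part of \eqref{Seq} at $p_k$ is linear in the singular factors. Let
\[
\widetilde S=\sum_{j\le d}t^jS_j,\qquad\widetilde U=\sum_{j\le d}t^jU_j .
\]
Up to a function that is regular at $p_k$, we have
\begin{equation}\label{linear}
(m+1)S_{m+1}=U_m-\sum_{j=0}^d[t^j]\Big(U_{m-j}(\widetilde S)\,\partial_\zeta\widetilde S\Big)-\sum_{j=0}^{d-1}\partial_\zeta\Big(S_{m-j}\,[t^j]\widetilde U(t,\widetilde S)\Big).
\end{equation}

Let $|t|\le N^{-11}$. The function $\widetilde S$ has no pole in $B_k(1/2)$, and $\widetilde U$ has no pole in $B_{k-1}(1/2)$. By Lemma \ref{rough} and the maximum principle,
\[
|\widetilde S-S_0|\le2N^{-4}\ \text{ in }B_k(1/2),\qquad|\widetilde U|\le2N^7\ \text{ in }B_{k-1}(1/2).
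\]
In the coordinate $\xi$, the map $\widetilde S$ therefore differs from the translation $S_0$ by $O(N^{-2})$. It maps $B_k(\rho_{m+1})$ into $B_{k-1}(1/2)$. By Rouch\'e's theorem, it has a holomorphic inverse $\widetilde S^{-1}:B_{k-1}(\rho_m)\to B_k(\rho_{m+1})$.

Take $\phi$ holomorphic in $B_k(\rho_{m+1})$ with $|\phi|\le1$. Multiply \eqref{linear} by $\phi$ and take the residue at $p_k$. Recall that at each $p_l$ with $l\ge1$, the principal part of $U_j$ is $1/(2i)$ times that of $S_j$. So the first term on the right contributes at most $\sigma_{m,k}/2$.

In the first sum we change variables. The residue of its $j$-th term equals
\[
\Res_{p_{k-1}}\Big(U_{m-j}\,[t^j](\phi\circ\widetilde S^{-1})\Big).
\]
By the Cauchy estimates in $t$, we have $|[t^j](\phi\circ\widetilde S^{-1})|\le N^{11j}$ in $B_{k-1}(\rho_m)$. So this residue is at most $\frac12N^{11j}\sigma_{m-j,k-1}$.

In the second sum we move the derivative onto $\phi$. In $B_k(\rho_m)$ we have $|\phi'|\le CN^3$ and $|[t^j]\widetilde U(t,\widetilde S)|\le2N^{7+11j}$. So the $j$-th term contributes at most $CN^{10+11j}\sigma_{m-j,k}$.

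Adding these bounds, we obtain
\[
(m+1)\sigma_{m+1,k}\le\tfrac12\sigma_{m,k-1}+\sum_{j=1}^dN^{11j}\big(\sigma_{m-j,k-1}+\sigma_{m+1-j,k}\big).
\]
Multiplication by $2^{m+1}m!$ gives
\[
\nu_{m+1,k}\le\nu_{m,k-1}+\sum_{j=1}^dN^{13j}\big(\nu_{m-j,k-1}+\nu_{m+1-j,k}\big).
\]
The pair $(m,k-1)$ has defect $d$, and both pairs in the $j$-th term have defect $d-j$. By the induction hypothesis, the right side is at most
\[
(1+1/N)^mN^{27d}\Big(1+2\sum_{j\ge1}N^{-14j}\Big).
\]
This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coefficient}]
Let $\lambda=\lambda_N$, and write
\[
\exp\Big(i\lambda\frac{\zeta-x(t)}{\mu(t)}\Big)=\sum_{l\ge0}t^le_l(\zeta).
\]
Since $x(0)=0$ and $\mu(0)=1$, we have $e_0=e^{i\lambda\zeta}$. The Cauchy estimates on the circle $|t|=c/\lambda$ give
\[
|e_l(\zeta)|\le C(C\lambda)^le^{-\lambda\im\zeta},\qquad\zeta\in\Omega(0).
\]
By \eqref{Eformal} and Lemma \ref{poles},
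\[
[t^N]E=\sum_{m=0}^N\sum_{k=1}^{m+1}\Res_{p_k}(S_me_{N-m}).
\]
There is a single term with $k=N+1$, and its modulus is
\[
R=\frac{2^{-N}}{N!}\,e^{-\lambda/(N+1)}.
\]

Consider a term with $j=N+1-k\ge1$. There are $j+1$ such terms, and for each of them $N-m\le j$ and $m+1-k\le j$. In $B_k(1/2)$,
\[
\im\zeta\ge\frac1{k+1/2}\ge\frac1{N+1}+\frac j{3N^2}.
\]
By Lemma \ref{fine}, and since $\lambda\le N^3$, the term is bounded by
\[
CR\,(2N)^jN^{27j}(C\lambda)^je^{-\lambda j/(3N^2)}\le R\,N^{32j}N^{-100j/3}\le R\,N^{-j}.
\]
For large $N$ the sum of all these terms is at most $R/2$. Hence
\[
|[t^N]E|\ge R/2\ge e^{-102N\log N}. \qedhere
\]
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{cauchy}]
We use the Plemelj--Privalov theorem \cite[Chapter 2]{Mu}:
\[
\|\Ca[a,b]\|_{C^\gamma(\Ext a)}\le C\big(\gamma,[a],\|a\|_{1,\gamma}\big)\|b\|_{C^\gamma}.
\]
Integration by parts gives $\Ca[a,b]'=\Ca[a,b'/a']$. So $f^{(j)}=\Ca[a,b_j]$, where $b_0=b$ and $b_{j+1}=b_j'/a'$. This bounds $f^{(j)}$ in $C^\gamma(\Ext a)$ for $j\le k$.

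Any two points $\zeta,\zeta'\in\Ext a$ can be joined in $\Ext a$ by a path of length at most $C|\zeta-\zeta'|$. To see this, follow the segment between them, and replace the part between its first and last intersections with the curve by an arc of the curve. Integrating along such paths, we see that $f$ is Lipschitz, and that for $j<k$,
\[
f^{(j)}(\zeta')-f^{(j)}(\zeta)-f^{(j+1)}(\zeta)(\zeta'-\zeta)=O(|\zeta'-\zeta|^{1+\gamma}).
\]
Hence the chain rule applies to $f\circ e$ up to order $k$, and gives the bound in $C^{k,\gamma}$.

If $k\ge2$, then $b_k$ is affine in $a^{(k)}$ and $b^{(k)}$, with coefficients controlled in $C^\gamma$ by $[a]$ and $M_{k-1}$. The only terms of $(f\circ e)^{(k)}$ that involve derivatives of order $k$ are $f^{(k)}(e)(e')^k$ and $f'(e)e^{(k)}$. This gives \eqref{tame}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
Replace $\lambda/\mu(t)$ by $\lambda$. Near the contact point, write the curve as
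\[
\zeta(y)=x(t)+y+if(y),\qquad f\in G^s,\quad f\ge0 .
\]
Since $s>1$, there is a cutoff function of class $G^s$ that is supported in this neighborhood and equals $1$ near $y=0$. Away from the contact point we have $\im\zeta\ge c$, so that part of the integral \eqref{E} is $O(e^{-c\lambda})$. What remains has the form
\[
I=\int b(y)\,e^{i\lambda(\zeta(y)-x(t))}\,dy,
\]
with $b\in G^s$ compactly supported. Let $\theta=1/\zeta'$, which is in $G^s$, and let $Lb=(\theta b)'$. The exponential has modulus at most $1$. Integrating by parts $n$ times, we get
\[
|I|\le C\lambda^{-n}\|L^nb\|_{L^\infty}.
\]

For $j\le n$, the $j$-th derivatives of $b$ and $\theta$ are bounded by $C_0Q^jj!$, where $Q=C_0n^{s-1}$. These numbers are the derivatives of $C_0/(1-Qy)$ at $y=0$. Replacing both $b$ and $\theta$ by this majorant, we find
\[
\|L^nb\|_{L^\infty}\le C_0^{n+1}(2Q)^nn!\le C^{n+1}n^{sn}.
\]
Choosing $n=\lfloor c\lambda^{1/s}\rfloor$ with a small $c$ gives $|I|\le Ce^{-n}$.
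\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} C. Bardos and S. Benachour, \emph{Domaine d'analyticit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\mathbb R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{4} (1977), 647--687.

\bibitem{BC} A. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. \textbf{152} (1993), 19--28.

\bibitem{BV} E. Bonnetier and M. Vogelius, \emph{An elliptic regularity result for a composite medium with ``touching'' fibers of circular cross-section}, SIAM J. Math. Anal. \textbf{31} (2000), 651--677.

\bibitem{BM} J. M. Burgu\'es and J. Mateu, \emph{On the analyticity of the trajectories of the particles in the planar patch problem for some active scalar equations}, Discrete Contin. Dyn. Syst. \textbf{42} (2022).

\bibitem{Ch} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. \textbf{26} (1993), 517--542.

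\bibitem{Da} P. J. Davis, \emph{The Schwarz Function and Its Applications}, Mathematical Association of America, 1974.

\bibitem{De} N. Depauw, \emph{Poche de tourbillon pour Euler 2D dans un ouvert \`a bord}, J. Math. Pures Appl. \textbf{78} (1999), 313--351.

\bibitem{Du} A. Dutrifoy, \emph{On 3-D vortex patches in bounded domains}, Comm. Partial Differential Equations \textbf{28} (2003), 1237--1263.

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. \textbf{184} (2016), 909--948.

\bibitem{KV} I. Kukavica and V. Vicol, \emph{On the analyticity and Gevrey-class regularity up to the boundary for the Euler equations}, Nonlinearity \textbf{24} (2011), 765--796.

\bibitem{MB} A. Majda and A. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{Mu} N. I. Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.

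\bibitem{Ra} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{Sa} P. G. Saffman, \emph{Vortex Dynamics}, Cambridge University Press, 1992.

\bibitem{Se} P. Serfati, \emph{Structures holomorphes \`a faible r\'egularit\'e spatiale en m\'ecanique des fluides}, J. Math. Pures Appl. \textbf{74} (1995), 95--104.

\bibitem{Y} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}

\end{document}
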